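\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{exam}[equation]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ess}{\mathscr S}
\newcommand{\hol}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Linear, Complete and Scalar Norm Preserving Extensions of Holomorphic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every connected analytic subvariety $V$ has a pseudoconvex neighborhood to which bounded holomorphic functions, with values in any Banach space, extend linearly and without enlarging the closed convex hull of their range. We then build neighborhoods whose extension behavior is prescribed in advance. It follows that norm preserving extension of scalar functions does not imply that of matrix-valued functions. We characterize the $V$ for which it does; among domains bounded by finitely many Jordan curves, these are the simply and doubly connected ones. We also find the best constant for extending $m\times m$ functions when $k\times k$ functions extend isometrically.
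\end{abstract}

\section{Introduction}

A {\em Cartan pair} $(\Omega,V)$ consists of a pseudoconvex domain $\Omega\subset\C^n$ and a closed analytic subvariety $V$ of it. Call it a {\em $k$-np pair} if each bounded holomorphic function from $V$ to the $k\times k$ matrices $M_k$ has a holomorphic extension to $\Omega$ of the same supremum norm. For $k=1$ we say {\em np pair}. If the same holds for functions with values in $B(\mathcal H)$, $\mathcal H$ separable, the pair is a {\em complete np pair}.

In the bidisk and the ball, sufficiently regular np sets are retracts \cite{am,km}, though this fails in the symmetrized bidisk \cite{aly}. Agler, Kosi\'nski and M\textsuperscript{c}Carthy showed in \cite{akm1} that every connected $V$ is part of some np pair, and in \cite[Thm.~1.3]{akm2} that it is part of some complete np pair. They left two questions.
\begin{enumerate}
\item Is every connected $V$ part of a pair with a linear isometric extension operator on all of $H^\infty(V)$? This is asked in \cite{akm1}, where it is proved for two crossed disks. In \cite{akm2} such an operator is found on the functions vanishing at a point.
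\item Is every np pair a complete np pair? This is \cite[Question 1.4]{akm2}. By \cite[Thm.~1.5]{akm2}, it is so when $V$ is two crossed disks.
\end{enumerate}
We answer both. Our first theorem strengthens \cite[Thm.~1.3]{akm2} and gives a positive answer to the first question.

\begin{thm}\label{linear}
Let $(\Omega,V)$ be a Cartan pair with $V$ connected. There are a pseudoconvex domain $G$, with $V\subset G\subset\Omega$, and a linear isometric extension operator $E:H^\infty(V)\to H^\infty(G)$ with $E1=1$. Moreover, if $Y$ is any Banach space and $f:V\to Y$ is bounded and holomorphic, then the equations $y^*\circ F=E(y^*\circ f)$, $y^*\in Y^*$, define a holomorphic extension $F:G\to Y$, and
\[
F(G)\subset\overline{\operatorname{conv}}\,f(V).
\]
\end{thm}

We prove this in Section~\ref{seclin}. In Section~\ref{secnet} we use it to show that, with one more variable, the functions that extend can be prescribed. Say that $V\subset\C^n$ is {\em tame} if it is not dense in $\C^n$, and either is closed in $\C^n$ or has finitely many irreducible components. Since $\Omega$ embeds properly in some $\C^N$, every $V$ is biholomorphic to a tame one.

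\begin{thm}\label{prescribe}
Let $(\Omega,V)$ be a Cartan pair in $\C^n$, with $V$ connected, tame and not a point. Let $Z$ be a domain in a separable Banach space, and let $\Psi:V\to Z$ be holomorphic. Then there is a Cartan pair $(G,V\times\{0\})$ in $\C^{n+1}$, with $G\cap\{z_{n+1}=0\}\subset\Omega\times\{0\}$, that has the following property. For every Banach space $Y$ and every $C\ge0$, a function $f:V\to Y$ has a holomorphic extension to $G$ bounded by $C$ if and only if $f=\Phi\circ\Psi$ for some holomorphic $\Phi:Z\to Y$ bounded by $C$.
\end{thm}

In Section~\ref{seccrit} we deduce a necessary and sufficient condition on $V$ for every np pair containing it to be complete, and show that it fails for three crossed disks. So the answer to the second question is no. In Section~\ref{secplane} we decide the condition for finitely connected plane domains.

\begin{thm}\label{plane}
Let $U\subset\C$ be a bounded domain whose boundary consists of $g+1$ disjoint Jordan curves.

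(i) If $g\le1$, every np pair $(G,V)$ with $V$ biholomorphic to $U$ is complete.

(ii) If $g\ge2$, there is a bounded pseudoconvex domain $G\subset\C^2$ with $G\cap\{z_2=0\}=U\times\{0\}$ such that $(G,U\times\{0\})$ is np but not $2$-np.
\end{thm}

Thus there are counterexamples with $V$ smooth, in the lowest possible dimension and matrix size. Theorem~\ref{plane} has a consequence in operator theory.

\begin{cor}\label{dilation}
If $g\ge2$, there is a Hilbert space operator for which $\overline U$ is a spectral set but not a complete spectral set.
\end{cor}

In other words, rational dilation fails on $U$. It holds on the annulus by Agler's theorem \cite{ag}. Its failure was shown for a particular domain with two holes by Agler, Harland and Raphael \cite{ahr}, for smoothly bounded domains with two holes by Dritschel and McCullough \cite{dm}, and for symmetric domains with more holes by Pickering \cite{pi}. We know of no earlier proof for all $g\ge 2$ that does not assume symmetry.

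Finally, in Section~\ref{secconst} we determine how large the gap between matrix sizes can be. For $1\le k\le m$ let
\[
\gamma_{k,m}=\prod_{j=k+1}^m\Big(\frac{2j}{2j-1}\Big)^2 .
\]
For example, $\gamma_{1,2}=16/9$, and $\gamma_{1,m}\sim\pi m/4$.

\begin{thm}\label{constants}
Let $k\ge1$.

(i) If $(G,V)$ is $k$-np and $m\ge k$, every bounded holomorphic $f:V\to M_m$ has an extension to $G$ of norm at most $\gamma_{k,m}\|f\|$.

(ii) There is a $k$-np pair $(G,V)$ in $\C^2$ for which the constant in (i) is the best possible for every $m\ge k$. This pair is not $(k+1)$-np, and some bounded holomorphic $f:V\to B(\ell^2)$ has no bounded holomorphic extension to $G$.
\end{thm}

The curve in (ii) is unbounded and has infinitely many nodes. We have not decided the condition of Section~\ref{seccrit} for bordered Riemann surfaces of positive genus, or for infinitely connected plane domains.

\section{Notation}\label{secnot}

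We write $\ess(V,Y)$ for the holomorphic maps from $V$ to the closed unit ball of a Banach space $Y$, and $\ess_a(V,Y)$ for those that vanish at $a$. When $Y=\C$ it is omitted. A map on a variety is holomorphic if it is locally the restriction of a holomorphic map on an open set. Recall that a bounded map on an open set is holomorphic as soon as its compositions with a norming set of functionals are holomorphic on complex lines. The Pauli matrices are
$\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\sigma_2=\left(\begin{smallmatrix}0&-i\\i&0\end{smallmatrix}\right)$.

We use three facts about a Cartan pair $(\Omega,V)$ with $V$ connected and $a\in V$.
\begin{itemize}
\item[(A)] Montel's theorem holds in $\hol(V)$, and the restriction map $\hol(\Omega)\to\hol(V)$ has a continuous, possibly nonlinear, right inverse \cite{akm1}. In particular $\ess_a(V)$ is compact and metrizable. Its elements map $V$ into $\D$.
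\item[(B)] The pair is $k$-np if every element of $\ess_a(V,M_k)$ extends to an element of $\ess(\Omega,M_k)$. The proof of \cite[Lem.~3.3]{akm2}, by M\"obius maps of the matrix ball, works for each fixed $k$.
\item[(C)] The pair is complete np if it is $k$-np for all $k$. Indeed, one extends the finite compressions of $f$ and applies Montel's theorem in the weak operator topology \cite[Lem.~3.2]{akm2}.
\end{itemize}

\section{Linear np pairs}\label{seclin}

As in \cite{akm2}, we get linearity from minimal extensions in a Bergman space. The new step is to cut down the domain using functions of positive real part, in place of Schur functions.

\begin{proof}[Proof of Theorem~\ref{linear}]
Fix $a\in V$ and let $\mathcal P=\{h\in\hol(V):\re h>0,\ h(a)=1\}$. This is the Cayley transform of $\ess_a(V)$, so it is compact. By (A), it is the restriction to $V$ of a compact set $\mathcal L\subset\hol(\Omega)$. The function $M=\sup_{F\in\mathcal L}|F|$ is continuous. Let $\mathcal H$ be the Bergman space on $\Omega$ with weight $e^{-|z|^2}/(1+M(z)^2)$. Then $\mathcal L$ is bounded in $\mathcal H$.

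Let $\mathcal N=\{F\in\mathcal H:F|_V=0\}$. For $f\in\mathcal H|_V$, let $Tf$ be the unique extension of $f$ in $\mathcal N^\perp$. The map $T$ is linear, and $T(\mathcal P)$ is bounded in $\mathcal H$. We have $1\in\mathcal P$, and $1+(f-f(a))/3\in\mathcal P$ for $f\in\ess(V)$. So $T$ is defined and bounded on $H^\infty(V)$. Put
\[
Ef=f(a)+T(f-f(a)),\qquad u(z)=\sup_{h\in\mathcal P}\big(-\re Eh(z)\big).
\]
The family $E(\mathcal P)$ is locally bounded on $\Omega$, hence equicontinuous, so $u$ is continuous and plurisubharmonic. Since $\mathcal P$ is compact, $u<0$ on $V$. Let $G$ be the component of $\{u<0\}$ that contains $V$. It is pseudoconvex.

Suppose $f\in H^\infty(V)$ and $\re f>c$. Then $f-c$ is a positive multiple of an element of $\mathcal P$ plus an imaginary constant. As $E1=1$, we get
\begin{equation}\label{halfplane}
\re f>c\ \text{ on }V\quad\Longrightarrow\quad\re Ef>c\ \text{ on }G .
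\end{equation}
Applying this to unimodular multiples of $f$ shows that $E$ is isometric.

If a bounded net $f_\alpha$ in $H^\infty(V)$ converges pointwise to $f$, every weak cluster point of $Tf_\alpha$ lies in $\mathcal N^\perp$ and extends $f$. Therefore
\begin{equation}\label{pointwise}
Ef_\alpha(z)\to Ef(z)\qquad(z\in G).
\end{equation}
Now let $f:V\to Y$ be bounded and holomorphic, and let $z\in G$. By \eqref{pointwise}, the linear functional $y^*\mapsto E(y^*\circ f)(z)$ is weak-$*$ continuous on the unit ball of $Y^*$. By the Krein--\v Smulian theorem it is evaluation at a vector $F(z)\in Y$. The map $F$ is bounded and weakly holomorphic, hence holomorphic, and it extends $f$. By \eqref{halfplane} and the Hahn--Banach theorem, $F(z)\in\overline{\operatorname{conv}}\,f(V)$.
\end{proof}

\section{Networks of disks}\label{secnet}

We shall imitate $Z$ by a curve. Points of $Z$ will be represented by vertical lines, on which bounded functions are constant, and analytic disks in $Z$ by disks that cross these lines.

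Fix an open set $\Omega\subset\C^n$, and an infinite set $S\subset\C^n$ such that $\overline S$ is countable and each point of $S$ is isolated in $\overline S$. A {\em pattern} is a map $\theta:\tau\to S$, where $\tau$ is a nonempty finite subset of $\D\cap\mathbb Q(i)$. List all the patterns as $\theta_j:\tau_j\to S$, $j\ge1$. Choose polynomial maps $p_j:\C\to\C^n$ with $p_j=\theta_j$ and $p_j'\ne0$ at the points of $\tau_j$, and let
\[
\iota_j(s)=(p_j(s),\,s+3j),\qquad E_j=\big(\D\cap p_j^{-1}(\overline S)\big)\setminus\tau_j .
\]
The set $E_j$ is countable. It is relatively closed in $\D$, because the points of $\tau_j$ are isolated in $p_j^{-1}(\overline S)$. Let $O$ be the complement in $\C^{n+1}$ of the closed set
\[
\big((\C^n\setminus\Omega)\times\{0\}\big)\ \cup\ \big((\overline S\setminus S)\times\C\big)\ \cup\ \bigcup_j\iota_j(E_j\cup\partial\D).
\]
For $x\in S$ and $j\ge1$ put
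\[
L_x=(\{x\}\times\C)\cap O,\qquad W_j=\iota_j(\overline\D)\cap O=\iota_j(\D\setminus E_j).
\]
These form a locally finite family of smooth, connected, closed curves in $O$. Each $L_x$ is a complex line with a closed discrete set removed. The $W_j$ are disjoint from each other and from $\{z_{n+1}=0\}$. The only intersections in the family are the points $\iota_j(s)$, $s\in\tau_j$, where $W_j$ meets $L_{\theta_j(s)}$ with independent tangents. So a map on a union of these curves is holomorphic if it is holomorphic on each of them.

Let $Z$ be a domain in a separable Banach space $\X$. A {\em labeling} is a map $\ell$ from a subset $S_\ell$ of $S$ onto $Z\cap\X_0$, where $\X_0$ is a countable dense $\mathbb Q(i)$-linear subspace of $\X$. Call $\theta_j$ {\em admissible} if its values lie in $S_\ell$ and there is a holomorphic $\pi_j:\D\to Z$ that agrees with $\ell\circ\theta_j$ on $\tau_j$. Let $X(\ell)$ be the union of the $L_x$ with $x\in S_\ell$ and the $W_j$ with $\theta_j$ admissible.

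\begin{prop}\label{network}
The set $X(\ell)$ is a connected subvariety of $O$. Let $Y$ be a Banach space. For each $\Phi\in\ess(Z,Y)$ there is $F\in\ess(X(\ell),Y)$ such that
\begin{equation}\label{onlines}
F\equiv\Phi(\ell(x))\ \text{ on }L_x\qquad(x\in S_\ell).
\end{equation}
Conversely, for each $F\in\ess(X(\ell),Y)$ there is $\Phi\in\ess(Z,Y)$ satisfying \eqref{onlines}.
\end{prop}

\begin{proof}
Given $\Phi$, define $F$ on the lines by \eqref{onlines}, and on $W_j$ by $\Phi\circ\pi_j\circ\iota_j^{-1}$.

Now let $F$ be given. Closed countable sets are removable for bounded holomorphic functions. So $F$ has a constant value $F_x$ on $L_x$, and for admissible $\theta_j$ and $\|y^*\|\le1$ the function $y^*\circ F\circ\iota_j$ extends to an element of $\ess(\D)$.

Suppose $Z$ contains the ball of radius $r$ about $\ell(x)$, and $\|\ell(x')-\ell(x)\|<r$. For rational $s$ with $\|\ell(x')-\ell(x)\|/r<s<1$, an affine disk shows that the pattern $0\mapsto x$, $s\mapsto x'$ is admissible. Thus $L_x$ and $L_{x'}$ are joined in $X(\ell)$. As $Z$ is connected, it follows that $X(\ell)$ is connected. Schwarz's lemma gives $\|F_x-F_{x'}\|\le2s$, and hence
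\[
\|F_x-F_{x'}\|\le\frac2r\,\|\ell(x)-\ell(x')\| .
\]
So $\Phi(\ell(x))=F_x$ is well defined on $Z\cap\X_0$, and extends continuously to $Z$ with norm at most $1$.

Let $\zeta,v\in\X_0$ with $\zeta+\D v\subset Z$, and let $\|y^*\|\le1$. For each nonempty finite $\tau\subset\D\cap\mathbb Q(i)$ there is a pattern with $\ell(\theta(s))=\zeta+sv$ on $\tau$, and it is admissible. So $s\mapsto y^*\Phi(\zeta+sv)$ agrees on $\tau$ with an element of $\ess(\D)$. By Montel's theorem and continuity, it is holomorphic on $\D$. Since $\X_0$ is dense, $y^*\circ\Phi$ is holomorphic on every complex line in $Z$. Therefore $\Phi$ is holomorphic.
\end{proof}

\begin{lem}\label{siu}
Let $X$ be a connected subvariety of an open set $O\subset\C^N$, and suppose its irreducible components are Stein. Then there is a Cartan pair $(G,X)$ with $G\subset O$ such that, for all Banach spaces $Y$, every element of $\ess(X,Y)$ extends to an element of $\ess(G,Y)$.
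\end{lem}

\begin{proof}
A reduced complex space is Stein if and only if its normalization is \cite{na}, so $X$ is Stein. By Siu's theorem \cite{siu}, a Stein subvariety of $O$ has a Stein open neighborhood in $O$. Apply Theorem~\ref{linear} to the component of this neighborhood that contains $X$.
\end{proof}

\begin{lem}\label{unique}
Let $V$ be as in Theorem~\ref{prescribe}. There is a nonempty countable set $\Lambda\subset V$, with no accumulation point in $V$ and only finitely many in $\C^n$, such that no nonzero element of $H^\infty(V)$ vanishes on $\Lambda$.
\end{lem}

\begin{proof}
The irreducible components $V_i$ of $V$ are not compact. For each $i$ choose points $b_{ij}\in V_i$ that converge, as $j\to\infty$, to $\infty$ or to a point outside $V$. If $V$ is closed in $\C^n$, arrange that $|b_{ij}|>i+j$. Let $C_j$ be a compact exhaustion of $V$.

A holomorphic function that vanishes on $V_i\cap\{|z-b_{ij}|<1/j\}$ vanishes on $V_i$. As $\ess(V)$ is compact, this set has a nonempty finite subset $\Lambda_{ij}$ such that every $f\in\ess(V)$ vanishing on $\Lambda_{ij}$ satisfies $|f|<1/j$ on $V_i\cap C_j$. Take $\Lambda=\bigcup\Lambda_{ij}$.
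\end{proof}

\begin{proof}[Proof of Theorem~\ref{prescribe}]
Let $S=\Lambda\cup S'$, where $S'$ is a sequence of distinct points of $\C^n\setminus\overline V$ converging to another point of $\C^n\setminus\overline V$. Construct the network for $\Omega$ and $S$. Choose $\X_0$ to contain $\Psi(\Lambda)$, and extend $\Psi|_\Lambda$ to a labeling $\ell:S\to Z\cap\X_0$. Then
\[
X=(V\times\{0\})\cup X(\ell)
\]
is a connected subvariety of $O$. Its two parts meet exactly at the points $(\lambda,0)\in L_\lambda$, $\lambda\in\Lambda$. Its irreducible components are those of $V$ together with copies of plane domains, so they are Stein. Let $G$ be given by Lemma~\ref{siu}.

Suppose $f=\Phi\circ\Psi$ with $\|\Phi\|\le C$. Proposition~\ref{network} gives a function on $X(\ell)$, bounded by $C$, that equals $f(\lambda)$ on $L_\lambda$. Together with $f$ it defines a function on $X$. This function is holomorphic, since near $(\lambda,0)$ it is the restriction of a local extension of $f$ that is independent of $z_{n+1}$. It therefore extends to $G$ with the same bound.

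Conversely, suppose $F$ extends $f$ to $G$ and $\|F\|\le C$. Applying Proposition~\ref{network} to $F|_{X(\ell)}$, we get $\Phi$ with $\|\Phi\|\le C$ and $f=\Phi\circ\Psi$ on $\Lambda$. By Lemma~\ref{unique}, applied after composing with functionals, $f=\Phi\circ\Psi$ on $V$.
\end{proof}

\section{Scalar vs. complete}\label{seccrit}

Let $(\Omega,V)$ be a Cartan pair with $V$ connected and not a point, and fix $a\in V$. Put $K=\ess_a(V)$, and let $Z_V$ be the open unit ball of the separable space $C(K)$. Define
\[
\Psi_V:V\to Z_V,\qquad\Psi_V(z)(\psi)=\psi(z).
\]
This is the evaluation map familiar from the theory of test functions. It is holomorphic, because by \eqref{pointwise} it is the restriction of the bounded $C(K)$-valued map $z\mapsto(\psi\mapsto E\psi(z))$.

\begin{thm}\label{criterion}
For each $m\ge1$, the following are equivalent.

(i) Every np pair $(G,V')$ with $V'$ biholomorphic to $V$ is $m$-np.

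(ii) Every $f\in\ess(V,M_m)$ equals $\Phi\circ\Psi_V$ for some $\Phi\in\ess(Z_V,M_m)$.

(iii) Every $f\in\ess(V,M_m)$ is a pointwise limit of functions $\Phi(\psi_1,\dots,\psi_N)$, where $N\ge1$, $\psi_j\in\ess_a(V)$ and $\Phi\in\ess(\D^N,M_m)$.

\noindent Consequently, all such np pairs are complete if and only if (iii) holds for every $m$.
\end{thm}

\begin{proof}
(i) $\Rightarrow$ (ii). We may assume that $V$ is tame. Let $G$ be given by Theorem~\ref{prescribe} for $\Psi_V$. Each $\psi\in K$ is the composition of $\Psi_V$ with evaluation at $\psi$. So by (B) the pair is np. By (i) it is $m$-np, and this is (ii).

(ii) $\Rightarrow$ (iii). Let $\chi_1,\dots,\chi_N$ be a partition of unity on $K$, with $\chi_j$ supported in a ball of radius $\delta$ about $\psi_j$. The map $\zeta\mapsto\sum\zeta_j\chi_j$ sends $\D^N$ into $Z_V$. For each $z\in V$, we have $\sum\psi_j(z)\chi_j\to\Psi_V(z)$ in $C(K)$ as $\delta\to0$.

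(iii) $\Rightarrow$ (i). Extend each $\psi_j$ to a map $G\to\D$, compose with $\Phi$, and use Montel's theorem.

The last assertion follows from (C).
\end{proof}

The next example shows that \cite[Thm.~1.5]{akm2} does not extend to three disks. The obstruction is the one in Parrott's example \cite{pa}.

\begin{exam}
Let $V\subset\D^3$ be the union of the three coordinate disks, and let $a=0$. Put $(U_1,U_2,U_3)=(\sigma_1,\sigma_2,I)$. Then $f=\sum z_jU_j$ is in $\ess(V,M_2)$. Suppose $f=\Phi\circ\Psi_V$ with $\|\Phi\|\le1$. The derivative $D\Phi(0)$ is a contraction from $C(K)$ to $M_2$. Write it as $v\mapsto\int vb\,d\mu$, with $\mu\geq 0$ and $b\in L^1(\mu,M_2)$. It sends the function $v_j(\psi)=\partial_j\psi(0)$, which has norm $1$, to $U_j$. For every unit vector $x$,
\[
1=\int v_j\langle U_j^*bx,x\rangle\,d\mu\le\int|\langle bx,U_jx\rangle|\,d\mu\le1 .
\]
So at almost every point where $b\ne0$, we have $|v_j|=1$ and $v_jU_j^*b\ge0$. This gives $b=\overline{v_j}\,U_j(b^*b)^{1/2}$ for $j=1,2,3$. A nonzero vector in the range of $(b^*b)^{1/2}$ is then a common eigenvector of $\sigma_1$ and $\sigma_2$, which is impossible. Hence $V$ is part of an np pair that is not $2$-np.
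\end{exam}

\section{Plane domains}\label{secplane}

Until the proof of Theorem~\ref{plane}, assume that $U$ is bounded by disjoint circles $\Gamma_0,\dots,\Gamma_g$, with $g\ge2$. We use the classical function theory of $U$ freely; see \cite{fi}. Call a function {\em inner} if it is holomorphic near $\overline U$ and unitary on $\partial U$. A nonconstant scalar inner function maps each $\Gamma_j$ onto $\partial\D$, so it has at least $g+1$ zeros in $U$. By \cite{ah} there is one with exactly $g+1$ zeros; fix such a function $\phi$.

We first find a necessary condition for an inner function to factor through $\Psi_U$. We then violate it by a small perturbation of $\phi I$. The idea of perturbing a diagonal inner function comes from \cite{dm}.

\begin{lem}\label{julia}
Let $F$ be a nonconstant $M_2$-valued inner function, and suppose $F=\Phi\circ\Psi_U$ with $\Phi\in\ess(Z_U,M_2)$. Then there are a nonconstant scalar inner function $\psi$ and an $M_2$-valued function $A\not\equiv0$, holomorphic near $\overline U$, such that $\psi F^*A\ge0$ on $\partial U$.
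\end{lem}

\begin{proof}
The derivative $A(z)=D\Phi(\Psi_U(z))$ is an $M_2$-valued measure on $K$ that depends holomorphically on $z$. Choose a finite positive measure $\mu$ that dominates $A(z)$ for a countable dense set of $z$. Then $A$ is a holomorphic map into $L^1(\mu,M_2)$. It is a sum of $g+1$ power series, one for each boundary circle, with coefficients in $L^1(\mu,M_2)$. So we can choose jointly measurable densities $A(z,\psi)$ that are holomorphic in $z$ for almost every $\psi$. By the chain rule,
\begin{equation}\label{chain}
F'(z)=\int_KA(z,\psi)\,\psi'(z)\,d\mu(\psi).
\end{equation}
For $v\in Z_U$, the map $w\mapsto(w+v)/(1+\bar vw)$ is an automorphism of $Z_U$, and its derivative at $0$ is multiplication by $1-|v|^2$. So Schwarz's lemma gives, for unit vectors $x$ and $y$,
\begin{equation}\label{schwarz}
\int_K(1-|\psi(z)|^2)\,|\langle A(z,\psi)x,y\rangle|\,d\mu(\psi)\le1-|\langle F(z)x,y\rangle|^2 .
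\end{equation}

For $\xi\in\partial U$ let $\nu$ be the inner unit normal, and write $z=\xi+t\nu$ with $0<t<r$. Here $r$ is so small that the disks of radius $2r$ internally tangent to $\partial U$ lie in $U$. Put
\[
q_t=\frac{r\,(1-|\psi(z)|^2)}{t(2r-t)} .
\]
The Schwarz--Pick lemma on the tangent disk of radius $r$ gives $|\psi'(z)|\le q_t$. It also gives $q_t\ge c$ for some $c>0$ independent of $\psi,\xi,t$, because the functions $|\psi|$, $\psi\in K$, are uniformly bounded away from $1$ at the centers of these disks.

Fix a unit vector $x$, and let
\[
\alpha_t=\langle F(\xi)^*A(z,\psi)x,x\rangle,\qquad\kappa=-\langle\nu F(\xi)^*F'(\xi)x,x\rangle .
\]
As $F$ is unitary on $\partial U$, $\kappa$ is real. We have $\langle F(z)x,F(\xi)x\rangle=1-t\kappa+O(t^2)$. So \eqref{schwarz} with $y=F(\xi)x$, and \eqref{chain}, give
\begin{equation}\label{two}
\int q_t|\alpha_t|\,d\mu\le\kappa+O(t),\qquad\int\nu\psi'(z)\,\alpha_t\,d\mu=-\kappa+O(t),
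\end{equation}
uniformly in $\xi$ and $x$. By the first of these and polarization, $\int\|A(z,\psi)\|\,d\mu$ is bounded. By Fatou's lemma, $A(\cdot,\psi)$ is in the Hardy space $H^1(U,M_2)$ for almost every $\psi$. Thus $\alpha_t\to\alpha_0=\langle F(\xi)^*A(\xi,\psi)x,x\rangle$ for almost every $(\xi,\psi)$.

The function $q_t|\alpha_t|+\re(\nu\psi'(z)\alpha_t)$ is nonnegative, and by \eqref{two} its integral is $O(t)$. Applying Fatou's lemma on $\partial U\times K$, we find that almost everywhere
\[
\liminf_{t\to0}q_t|\alpha_t|<\infty,\qquad\liminf_{t\to0}\big(q_t|\alpha_t|+\re(\nu\psi'(z)\alpha_t)\big)=0 .
\]
If $\alpha_0\ne0$, the first relation lets us apply the Julia--Carath\'eodory theorem on the tangent disk. It says that $|\psi(\xi)|=1$, that $q_t\to q$ for some $q\in(0,\infty)$, and that $\nu\psi'(z)\to-q\psi(\xi)$. The second relation then says that $\psi(\xi)\alpha_0=|\alpha_0|$.

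Let $x$ range over a countable dense set. By \eqref{chain}, $A(\cdot,\psi)\not\equiv0$ for a set of $\psi$ of positive measure. We can therefore fix $\psi\in K$ such that $A=A(\cdot,\psi)$ is a nonzero $H^1$ function, and such that $|\psi|=1$ and $\psi F^*A\ge0$ almost everywhere on $\partial U$.

It remains to continue $\psi$ and $A$ across $\partial U$. Near $\partial U$, the function $\psi F^{-1}A$ is of class $H^1$ and has Hermitian boundary values, so it continues by reflection. Hence $\psi A$ is holomorphic near $\overline U$. Let $h$ be a nonzero entry of $A$, and let $b=\psi h$. In $U$, $\log|h|$ is at most the Poisson integral of its boundary values, which are those of $\log|b|$. By the Poisson--Jensen formula, $-\log|\psi|$ is at most the sum of the Green functions with poles at the finitely many zeros of $b$ in $U$. So $|\psi|\to1$ at $\partial U$, and $\psi$ continues by reflection. Then so does $A$. Finally, $\psi$ is not constant, since $\psi(a)=0$.
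\end{proof}

For $1\le j\le g$ let $u_j$ be the harmonic measure of $\Gamma_j$, and let $\omega_j=-2i\,\partial u_j$. These are holomorphic $1$-forms near $\overline U$. On $\partial U$, $\omega_j$ is the real measure $(\partial u_j/\partial n)\,ds$. They continue to a basis of the holomorphic $1$-forms on the Schottky double of $U$. Let $\mathcal A$ be the algebra of holomorphic functions on $U$ that are H\"older continuous of order $1/2$ on $\overline U$. A real $u\in C^{1/2}(\partial U)$ is the real part of an element of $\mathcal A$ if and only if $\int_{\partial U}u\,\omega_j=0$ for all $j$.

\begin{lem}\label{deform}
There are a continuous Hermitian function $H:\partial U\to M_2$ with $\int_{\partial U}H\omega_j=\sigma_j$ for $j=1,2$, and $M_2$-valued inner functions $F_\eps$ for small $\eps>0$, such that
\[
\bar\phi F_\eps=I+i\eps H+o(\eps)\quad\text{uniformly on }\partial U .
\]
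\end{lem}

\begin{proof}
We claim that $c(f)=(\int_{\partial U}f\omega_j)_{j=1}^g$ maps $\phi^{-1}\mathcal A$ onto $\C^g$. If not, a nonzero combination $\omega$ of the $\omega_j$ annihilates $\phi^{-1}\mathcal A$. By the residue theorem, $\eta=\omega/\phi$ has no poles in $U$. The continuation of $\phi$ to the double has no zeros outside $U$, so $\eta$ is holomorphic on the double. Hence $(\phi-1)\eta=\omega-\eta=\sum d_j\omega_j$ for some constants $d_j$. This form vanishes at a point of every boundary circle, namely where $\phi=1$. So the normal derivative of $u=\sum(\re d_j)u_j$ vanishes at a point of every circle. But $u$ is constant on each circle, so it attains its maximum at one of these points. By Hopf's lemma $u$ is constant, and hence $u=0$. The same applies to $\sum(\im d_j)u_j$. So $\eta=0$, a contradiction.

The claim has two consequences. First, every real $u\in C^{1/2}(\partial U)$ is the real part of an element of $\phi^{-1}\mathcal A$. To see this, choose $f$ with $c(f)=(\int u\,\omega_j)_j$; then $u-\re f$ is the real part of an element of $\mathcal A$.

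Second, for $l=1,2$ there is $h_l\in\phi^{-1}\mathcal A$ that is real on $\partial U$ and has $c(h_l)=e_l$. To see this, choose $f$ with $c(f)=e_l$, and subtract an element of $\mathcal A$ with the same imaginary part on $\partial U$. Put $H=h_1\sigma_1+h_2\sigma_2$.

Consider the smooth map $F\mapsto F^*F-I$ from $M_2(\mathcal A)$ to the Hermitian matrix functions of class $C^{1/2}$ on $\partial U$. Its derivative at $\phi I$ is $B\mapsto2\re(B/\phi)$. This is onto by the first consequence, and $i\phi H$ is in its kernel. Lyusternik's theorem says that when the derivative of a $C^1$ map between Banach spaces is onto, every vector in its kernel is tangent to the level set. We get $F_\eps=\phi I+i\eps\phi H+o(\eps)$ in $M_2(\mathcal A)$, unitary on $\partial U$. These functions continue across $\partial U$ by reflection.
\end{proof}

\begin{prop}\label{nofactor}
For small $\eps$, there is no $\Phi\in\ess(Z_U,M_2)$ with $F_\eps=\Phi\circ\Psi_U$.
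\end{prop}

\begin{proof}
Suppose there is such a $\Phi$ for a sequence $\eps\to0$. Let $\psi$ and $A$, which depend on $\eps$, be given by Lemma~\ref{julia}. On $\partial U$ put $R=\bar\phi F_\eps$ and $P=\psi F_\eps^*A\ge0$, so that
\[
\psi A=\phi RP .
\]
The matrix $P$ vanishes at only finitely many points. We may assume that $\|R-I\|\le1/2$, so $\re\tr(RP)\ge\frac12\tr P$.

For $\delta>0$ we have $\psi\tr A+\delta\phi=\phi\,(\tr(RP)+\delta)$ on $\partial U$. By the argument principle, this function has exactly $g+1$ zeros in $U$. By Hurwitz's theorem, $\psi\tr A$, which is not identically zero, has at most $g+1$. But $\psi$ alone has at least $g+1$. Hence $\tr A$ has no zeros in $U$.

Let $N=A/\tr A$. Off a finite subset of $\partial U$, put $\Pi=P/\tr P$, a positive matrix of trace $1$. Then
\begin{equation}\label{expand}
N=\frac{R\Pi}{\tr(R\Pi)}=\Pi+i\eps\big(H\Pi-\tr(H\Pi)\Pi\big)+o(\eps)
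\end{equation}
uniformly on $\partial U$. In particular $N$ has no poles on $\partial U$, so it is holomorphic near $\overline U$. By Cauchy's theorem $\int N\omega_j=0$. Since $\omega_j$ is real, $\int(\im N)\,\omega_j=0$, and therefore
\begin{equation}\label{period}
\int_{\partial U}\Big(\tfrac12(H\Pi+\Pi H)-\tr(H\Pi)\,\Pi\Big)\,\omega_j\longrightarrow0\qquad(\eps\to0).
\end{equation}

By \eqref{expand}, $N$ is uniformly bounded and $\im N\to0$ uniformly. If a bounded holomorphic function vanishes at $a$, its real and imaginary parts have the same $L^2$ norm for harmonic measure at $a$. So $N-N(a)\to0$ in $L^2(\partial U)$. After passing to a subsequence, $N$ and $\Pi$ converge in $L^2(\partial U)$ to a constant matrix $\Pi_0$ of trace $1$. Now \eqref{period} gives
\[
\tfrac12(\sigma_j\Pi_0+\Pi_0\sigma_j)=r_j\Pi_0,\qquad r_j=\tr(\sigma_j\Pi_0),\quad j=1,2 .
\]
The left-hand side equals $\frac12(\sigma_j+r_jI)$, so $\sigma_j=r_j(2\Pi_0-I)$. This makes $\sigma_1$ and $\sigma_2$ linearly dependent, which is false.
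\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane} and Corollary~\ref{dilation}]
By Koebe's theorem, $U$ is conformally equivalent to a domain bounded by circles, by a map that extends to a homeomorphism of the closures.

Let $g\ge2$. By Proposition~\ref{nofactor} there is $F\in\ess(U,M_2)$, continuous on $\overline U$, that is not $\Phi\circ\Psi_U$ for any $\Phi\in\ess(Z_U,M_2)$. Apply Theorem~\ref{prescribe} with $\Omega=V=U$ and $\Psi=\Psi_U$. As in the proof of Theorem~\ref{criterion}, we get an np pair $(G_0,U\times\{0\})$, and $F$ has no extension in $\ess(G_0,M_2)$. For large $\rho$, let $G_\rho$ be the component of $G_0\cap\{|z|<\rho\}$ containing $U\times\{0\}$. Each $(G_\rho,U\times\{0\})$ is an np pair, and $G_\rho$ increases to $G_0$. By Montel's theorem, $F$ has no extension in $\ess(G_\rho,M_2)$ once $\rho$ is large enough. This proves (ii).

Next let $g$ be arbitrary, and let $(G,V)$ be an np pair with $V$ identified with $U$. Let $J\subset H^\infty(G)$ be the ideal of functions vanishing on $V$. A quotient of a unital operator algebra by a proper closed ideal has a unital completely isometric representation on a Hilbert space \cite{brs}. As the pair is np, $H^\infty(G)/J$ is isometrically isomorphic to $H^\infty(U)$. So we get a unital isometric homomorphism $\varrho:H^\infty(U)\to B(\mathcal K)$ such that, for every matrix-valued $f$,
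\begin{equation}\label{quotient}
\|\varrho(f)\|=\min\{\|\tilde f\|_G:\tilde f|_V=f\}.
\end{equation}
The minimum is attained by Montel's theorem. The operator $T=\varrho(z)$ has $\overline U$ as a spectral set, and $f(T)=\varrho(f)$ for rational $f$ with poles off $\overline U$.

If $g\ge2$, take the pair from (ii). Then $\|\varrho(F)\|>1$. By Mergelyan's theorem, $F$ is a uniform limit on $\overline U$ of rational functions, so $\overline U$ is not a complete spectral set for $T$. This proves Corollary~\ref{dilation}.

If $g\le1$, we may take $U$ to be a disk or a round annulus. Then $\overline U$ is a complete spectral set for $T$, by the dilation theorems of Sz.-Nagy and of Agler \cite{ag}. By \eqref{quotient}, rational matrix functions extend with the same norm. The Fej\'er means of the Laurent series of $f\in\ess(U,M_m)$ are rational, are bounded by $1$, and converge pointwise to $f$. So by Montel's theorem the pair is $m$-np for every $m$, and (i) follows from (C).
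\end{proof}

\section{Sharp constants}\label{secconst}

Let $\Sigma_m$ be the unit sphere of $\C^m$, with its invariant probability measure, and let
\[
c_m=m\int_{\Sigma_m}|x_1|\,dx=\frac{\sqrt\pi\,m!}{2\,\Gamma(m+\frac12)}=\prod_{j=2}^m\frac{2j}{2j-1}.
\]
Thus $\gamma_{k,m}=(c_m/c_k)^2$. The number $c_m$ is the projection constant of $\ell^2_m$ \cite{ru}. The next lemma is a standard kind of trace duality computation; compare \cite{gl}.

\begin{lem}\label{factor}
Let $K$ be a compact metric space. Let $\alpha:M_m\to C(K,M_k)$ and $\beta:C(K,M_k)\to M_m$ be bounded linear maps, with $\|\alpha\|\le1$ and $\beta\alpha=\mathrm{id}$. Then $\|\beta\|\ge(c_m/c_k)^2$.
\end{lem}

\begin{proof}
First let $k=1$. Write $\beta v=\int vb\,d\mu$, with $\mu\ge0$ and $b\in L^1(\mu,M_m)$. Write $(\alpha T)(\psi)=\tr(Ta(\psi))$, where $a(\psi)$ has trace norm at most $1$. Taking the trace of the operator $\beta\alpha$ on $M_m$ gives
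\[
m^2=\int\tr(ab)\,d\mu\le\int\|b\|\,d\mu .
\]
For unit vectors $x,y$ we have $\|\beta\|\ge\int|\langle bx,y\rangle|\,d\mu$. The mean of $|\langle bx,y\rangle|$ over $y$ is $\|bx\|c_m/m$, and the mean of $\|bx\|$ over $x$ is at least $\|b\|c_m/m$. Hence $\|\beta\|\ge c_m^2$.

For general $k$, define $J:C(K,M_k)\to C(K\times\Sigma_k^2)$ and $Q:C(K\times\Sigma_k^2)\to C(K,M_k)$ by
\[
(JT)(\psi,x,y)=\langle T(\psi)x,y\rangle,\qquad(Qv)(\psi)=k^2\iint v(\psi,x,y)\,yx^*\,dx\,dy .
\]
Then $\|J\|=1$, $\|Q\|\le c_k^2$ and $QJ=\mathrm{id}$. Apply the first case to $J\alpha$ and $\beta Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{constants}]
(i) Let $f\in\ess(V,M_m)$. For orthogonal projections $P,Q\in M_m$ of rank $k$, the function $PfQ$ has an extension $F_{P,Q}\in\ess(G,M_m)$ with $F_{P,Q}=PF_{P,Q}Q$. The set of all such triples $(P,Q,F_{P,Q})$ is a compact metric space. So by the Kuratowski--Ryll-Nardzewski selection theorem we can choose $F_{P,Q}$ to be a Borel function of $(P,Q)$. For the invariant probability measure we have $\int P\,dP=(k/m)I$, so
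\[
F=\frac{m^2}{k^2}\iint F_{P,Q}\,dP\,dQ
\]
is a holomorphic extension of $f$.

Let $x,y$ be unit vectors. Then $|\langle F_{P,Q}x,y\rangle|\le\|Qx\|\,\|Py\|$. Averaging $|\langle y,v\rangle|$ first over unit vectors $v$ in the range of $P$, and then over $P$, gives
\[
\frac{c_k}{k}\int\|Py\|\,dP=\frac{c_m}{m}.
\]
Therefore $\|F\|\le(c_m/c_k)^2$.

(ii) Let $B$ be the open unit ball of the separable space of compact operators on $\ell^2$. Let $K=\ess_0(B,M_k)$, with the topology of pointwise convergence. This family is equicontinuous and closed, so $K$ is compact and metrizable. Let $Z$ be the open unit ball of $C(K,M_k)$. The formula $\Psi(T)(\psi)=\psi(T)$ defines a holomorphic map $\Psi:B\to Z$, with $\|\Psi(T)\|\le\|T\|$ by Schwarz's lemma.

Construct the network of Section~\ref{secnet} with $n=1$, $\Omega=\C$ and $S=\mathbb N$. Choose a labeling $\ell_1$ for $B$ defined on the odd integers. Extend $\Psi\circ\ell_1$ to a labeling $\ell$ for $Z$ defined on $\mathbb N$. Every pattern that is admissible for $\ell_1$ is admissible for $\ell$. So $V=X(\ell_1)$ is a connected subvariety of $X(\ell)$. Let $G\subset\C^2$ be given by Lemma~\ref{siu} for $X(\ell)$.

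We check that $(G,V)$ is $k$-np. Choose $a$ on a line $L_x$ with $\ell_1(x)=0$, and let $f\in\ess_a(V,M_k)$. By Proposition~\ref{network} there is $\psi\in K$ with $f=\psi(\ell_1(x))$ on $L_x$ for every odd $x$. Apply that proposition again, this time to the function on $Z$ given by evaluation at $\psi$. We get $F\in\ess(X(\ell),M_k)$ that agrees with $f$ on all the lines of $V$. Replace $F$ by $f$ on the disks $W_j$ that belong to $V$. Each node lies on a line, so the result is still holomorphic on $X(\ell)$. It extends $f$, and in turn extends to an element of $\ess(G,M_k)$. By (B), the pair is $k$-np.

Now apply Proposition~\ref{network} to the inclusion $B\to B(\ell^2)$. We get $f\in\ess(V,B(\ell^2))$ with $f=\ell_1(x)$ on $L_x$ for odd $x$. Let $f_m\in\ess(V,M_m)$ be its upper left $m\times m$ corner, and let $F$ be a bounded extension of $f_m$ to $G$. By Proposition~\ref{network} there is a holomorphic $\Phi:Z\to M_m$, with $\|\Phi\|\le\|F\|$, such that $\Phi(\Psi(T))$ is the upper left corner of $T$. This holds for $T$ in a dense subset of $B$, hence on all of $B$.

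Let $\alpha$ be the restriction of $D\Psi(0)$ to $M_m$, and let $\beta=D\Phi(0)$. Then $\beta\alpha=\mathrm{id}$, and the Cauchy estimates give $\|\alpha\|\le1$ and $\|\beta\|\le\|F\|$. By Lemma~\ref{factor}, $\|F\|\ge\gamma_{k,m}$. So the constant in (i) cannot be lowered. Since $\gamma_{k,k+1}>1$, the pair is not $(k+1)$-np. Since $\gamma_{k,m}\to\infty$ as $m\to\infty$, the function $f$ has no bounded extension to $G$.
\end{proof}

\end{document}
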